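# HERMITIAN OPERATORS AND THE ROTATION PROBLEM

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

A Banach space is called *transitive* if its group of surjective linear isometries acts transitively on the unit sphere. The rotation problem of Banach and Mazur [Ba] asks whether a separable transitive space must be a Hilbert space. We prove that over $\mathbf C$ the answer is positive as soon as the space carries one Hermitian operator which is not a multiple of the identity. Nothing else is assumed about the operator or about the space. The problem is not settled in full: for complex spaces it is reduced to those whose only norm-continuous one-parameter groups of isometries consist of scalars. All spaces below are complex.

Our starting point is [Za], where, following Lumer [Lu], the isometries of function spaces are recovered from their Hermitian operators. A key step there is finite-dimensional: a suitable Hermitian operator makes the isometry group transitive, and hence the norm Euclidean. Here we study how Hermitian operators and transitivity interact in infinite dimensions, with no lattice structure.

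Let us recall the closest earlier results. A transitive space is a Hilbert space if it has a Hermitian projection of rank one [KaWo] or, in the real case, an isometric reflection [SkZa] or a 1-complemented hyperplane [Ra]. These hypotheses involve an operator of finite rank, and a dense orbit suffices for the conclusion. Our theorem has to use both separability and exact transitivity, as $L_p$ and its ultrapowers show. A separable transitive space is known to be smooth and strictly convex [FeRo]. Surveys are given in [BeRo] and [CFR].

Separability enters through the theorem of Effros [Ef], which was applied to the rotation problem in [CDKKLM] and [Ca]. We derive from it an analogue of Amitsur's lemma on linearly dependent operators [Am]. With its help we find a square-zero element in the Lie algebra spanned by the Hermitian operators, then a $C^*$-algebra acting on a subspace, and finally a Hermitian operator of rank two. The algebraic steps adapt familiar devices: inner ideals [Be], the odd functional calculus of Jordan triples [Ka], and the associative coordinates of root-graded Lie algebras [BeMo]. What we need of them is proved below.

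## HERMITIAN OPERATORS

An operator $H$ on a Banach space $W$ is *Hermitian* if $e^{itH}$ is an isometry for all real $t$. Equivalently, $\varphi(Hx)$ is real whenever $\|x\|=\|\varphi\|=\varphi(x)=1$. Let $\mathrm{Herm}(W)$ be the set of these operators, and put $\mathfrak g(W)=\mathrm{Herm}(W)+i\,\mathrm{Herm}(W)$. We use the following facts [BoDu].

**(A)** $\mathrm{Herm}(W)$ is a real linear space, closed in the weak operator topology. A Hermitian operator has real spectrum, and its norm equals its spectral radius.

**(B)** $\mathfrak g(W)$ is a norm-closed Lie algebra containing $I$. The formula $(H_1+iH_2)^*=H_1-iH_2$ defines an involution on it, with $\|K^*\|\le2\|K\|$ and $[K,L]^*=[L^*,K^*]$. If a closed subspace $Y$ is invariant under $K$ and $K^*$, then $K|_Y\in\mathfrak g(Y)$ and $(K|_Y)^*=K^*|_Y$. (The star never denotes a Banach adjoint.)

**(C)** (Vidav–Palmer) A closed unital algebra of operators which lies in $\mathfrak g(W)$ and is stable under $*$ is a $C^*$-algebra for the operator norm and this involution.

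We also use spectral subspaces [Pe, §8.1]. For Hermitian $H$ and $f\in C_c^\infty(\mathbf R)$, the operator $f(H)$ is defined from $e^{itH}$ by Fourier inversion. It is non-zero if $f$ does not vanish identically on $\sigma(H)$. For closed $F\subset\mathbf R$, let $W(F)$ be the common kernel of all $f(H)$ with $\operatorname{supp}f\cap F=\emptyset$. Then
$$W\Big(\bigcap F_\alpha\Big)=\bigcap W(F_\alpha),\qquad W(F)=W(F\cap\sigma(H)),\qquad W(\emptyset)=0,$$
$$W(\{\lambda\})=\ker(H-\lambda),\qquad f(H)W\subset W(\operatorname{supp}f).$$
In particular, $W(F)\ne0$ if the interior of $F$ meets $\sigma(H)$. The operator $\operatorname{ad}H=[H,\cdot\,]$ is Hermitian on $\mathfrak g=\mathfrak g(W)$. For compact sets, its spectral subspaces satisfy
$$\mathfrak g(F)^*=\mathfrak g(-F),\qquad \mathfrak g(F_1)\,W(F_2)\subset W(F_1+F_2).\tag{1}$$
We write $W[a,b]$ for $W([a,b])$.

**Definition 1.** An element $K\in\mathfrak g(W)$ is *square-zero* if $K^2=(K^*)^2=0$. For such $K$ put $\Sigma(K)=\{t>0: t^2\in\sigma(K^*K)\}$.

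Below, $C_0(\Sigma)$ consists of real functions.

**Lemma 1.** *Let $K\in\mathfrak g=\mathfrak g(W)$ be square-zero, and let $\Sigma=\Sigma(K)$.*

*(a) If $L\in\mathfrak g$, then $KLK\in\mathfrak g$ and $(KLK)^*=K^*L^*K^*$.*

*(b) There is an injective linear map $f\mapsto K_f$ from $C_0(\Sigma)$ to $\mathfrak g$ such that $K_p=Kq(K^*K)$ for every real odd polynomial $p(t)=tq(t^2)$, and*
$$\|K_f\|,\ \|K_f^*\|\le\|f\|,\qquad K_fK_g=K_f^*K_g^*=0,\qquad K_fK_g^*K_h=K_{fgh}.$$
*In particular, $\Sigma\neq\emptyset$ if $K\ne0$.*

*(c) The formulas $e_{fg}=K_f^*K_g$ and $e'_{fg}=K_fK_g^*$ define injective contractive homomorphisms $e,e'$ of $C_0(\Sigma)$, with $e_fe'_g=e'_ge_f=0$. The operators $D_f=e_f-e'_f$ are Hermitian.*

*Proof.* Part (a) follows from $[K,[K,L]]=-2KLK$.

Put $K_{(n)}=K(K^*K)^n$. Since $[K,[K_{(n)},K^*]]=-2K_{(n+1)}$, induction gives $K_{(n)}\in\mathfrak g$ and $K_{(n)}^*=K^*(KK^*)^n$. Let $S=K+K^*$ and $S'=i(K-K^*)$. Both have square $K^*K+KK^*$. The two summands annihilate each other and have the same non-zero spectrum. Hence $\Sigma$ is the set of non-zero moduli of points of $\sigma(S)$, and also of $\sigma(S')$. For a real odd polynomial $p$, the operators
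$$p(S)=K_p+K_p^*,\qquad p(S')=i(K_p-K_p^*)$$
are Hermitian, so by (A) both have norm $\sup_\Sigma|p|$. Odd polynomials are dense in $C_0(\Sigma)$, and (b) follows by continuity.

Next, $K_{fk}^*K_g=K_f^*K_{kg}$. Indeed, this holds for odd polynomials $f,g$ and even polynomials $k$, and it extends by continuity. Thus $K_f^*K_g=\lim_uK_u^*K_{fg}$, where $u$ runs through an approximate unit of $C_0(\Sigma)$. So $e$ is well defined, linear and contractive. It is multiplicative by (b), and injective because $K_fe_f=K_{f^2}$. The same argument applies to $e'$. Finally, $D_{h^2}=[K_h^*,K_h]$ is Hermitian, and every $f$ is a difference of two squares. ∎

From now on $X$ is a separable transitive space having a non-scalar Hermitian operator, and $\mathfrak g=\mathfrak g(X)$. By Mazur's theorem the norm is Gâteaux differentiable at some point of the sphere, hence at all of them. For $x\neq0$ let $J(x)$ be the unique functional of norm one with $J(x)(x)=\|x\|$. If $H$ is Hermitian and $Hx=0$, uniqueness gives $J(x)\circ e^{itH}=J(x)$. Therefore
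$$H\in\mathrm{Herm}(X),\quad Hx=0\quad\Longrightarrow\quad J(x)\circ H=0.\tag{2}$$

**Lemma 2.** *Let $\mathcal L$ be a set of operators on $X$, invariant under conjugation by surjective isometries. Suppose that $K\in\mathcal L$, $x\ne0$ and $Kx=0$.*

*(a) For each $v\in X$ there are $K_k\in\mathcal L$ such that $K_k\to K$ strongly and $K_k(x+v/k)=0$ for all large $k$.*

*(b) If $\mathcal L$ is a linear space, then $KX\subset\overline{\mathcal Lx}$.*

*Proof.* In the strong operator topology, the isometry group of $X$ is a Polish group acting continuously and transitively on the sphere. By the theorem of Effros [Ef], its orbit maps are open. So there are surjective isometries $U_k$, tending strongly to $I$, such that $U_kx$ is proportional to $x+v/k$ for large $k$. Put $K_k=U_kKU_k^{-1}$. This proves (a). For (b), note that $Kv=\lim K_kv=\lim(-kK_k)x$. ∎

**Proposition 1.** *The algebra $\mathfrak g$ contains a non-zero square-zero element.*

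*Proof.* By (A), a non-scalar Hermitian operator $H$ has at least two spectral values. Normalize it so that $\min\sigma(H)=-1$ and $\max\sigma(H)=1$. The spectrum of $\operatorname{ad}H$ on $\mathfrak g$ is symmetric; let $m$ be its maximum. If $m>1$, choose $1<m'<m$. By (1), every non-zero element of $\mathfrak g[m',m]$ is square-zero, and we are done.

Suppose that $m\le1$. Call $K$ *raising* if $K\in\mathfrak g[\varepsilon,1]$ for some $\varepsilon>0$, and *lowering* if $K^*$ is raising. For each $\eta>0$, a partition of unity gives
$$\mathfrak g=\{\text{raising elements}\}+\{\text{lowering elements}\}+\mathfrak g[-\eta,\eta].\tag{3}$$
We reach a contradiction in five steps.

(i) *Raising elements map $X$ into $X[0,1]$, and lowering elements map $X$ into $X[-1,0]$.* Let $K\in\mathfrak g[\varepsilon,1]$ and $0<\eta<\varepsilon$. Take a non-zero $x\in X[1-\eta,1]$. Then $Kx=0$ by (1). By Lemma 2, $KX\subset\overline{\mathfrak gx}\subset X[-\eta,1]$. Now let $\eta\to0$. The second assertion is symmetric.

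(ii) *There is a point $\ell\in\sigma(H)$ with $0<\ell<1$.* Otherwise $1$ is isolated in $\sigma(H)$, so that $Hx=x$ for some $x\ne0$. Lemma 2 gives $(H-I)X\subset\overline{\mathfrak gx}\subset X[0,1]$. This is impossible, since $H-I$ maps the non-zero space $X[-1,-\frac12]$ injectively into itself.

(iii) *Raising elements vanish on $X[\varepsilon,1]$ for every $\varepsilon>0$.* By a partition of unity, it suffices to consider $K\in\mathfrak g[\theta,\theta+\eta]$ with $\theta>0$ and $0<\eta<\varepsilon$. Suppose that $v\in X[\varepsilon,1]$ and $Kv\ne0$. Since $K$ is nilpotent, there is $n\ge1$ with $w=K^nv\ne0$ and $Kw=0$. By (1), $K^*w\in X[\varepsilon-\eta,1]$. By (i), $K^*w\in X[-1,0]$. Hence $K^*w=0$. Both Hermitian parts of $K$ therefore annihilate $w$, and (2) gives $J(w)\circ K=0$. But $w\in KX$, a contradiction.

(iv) *Raising elements map $X$ into $X[-1,0]$.* Choose $\eta>0$ so that the intervals $F_\lambda=[\lambda-2\eta,\lambda+2\eta]$, $\lambda\in\{\ell,1\}$, are disjoint and lie in $(0,\infty)$. Take non-zero vectors $x_\lambda\in X[\lambda-\eta,\lambda+\eta]$. By (3), (i) and (iii),
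$$\mathfrak gx_\lambda\subset X([-1,0]\cup F_\lambda).$$
A raising element annihilates both vectors $x_\lambda$. By Lemma 2, its range lies in the intersection of these two spectral subspaces, which is $X[-1,0]$.

(v) Put $Y=X[-1,0]$. By (3), (i) and (iv), $\mathfrak gY\subset X[-1,\eta]$ for all $\eta>0$. Hence $Y$ is invariant under the closed associative algebra $\mathcal A$ generated by $\mathfrak g$. Take a non-zero $x\in Y$ and a function $f\in C_c^\infty(0,\infty)$ with $f(1)=1$. Then $f(H)\in\mathcal A$ and $f(H)x=0$. Lemma 2, applied to $\mathcal A$, gives $f(H)X\subset Y\cap X(\operatorname{supp}f)=0$. This contradicts $f(H)\ne0$. ∎

**Proposition 2.** *For every $x\ne0$ the space $\mathfrak gx$ is dense in $X$.*

*Proof.* By transitivity it is enough to treat one vector. Let $K\neq0$ be square-zero. Choose $f,g\in C_0(\Sigma(K))$ with $g\ne0$, $0\le f\le1$ and $fg=g$. Take $x\neq0$ in the range of $e_g$, and put $Y=\overline{\mathfrak gx}$.

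We have $D_fx=x$, and $K_h^*x=0$ for all $h$. By Lemma 2, $Y$ contains the ranges of $I-D_f$ and of all $K_h^*$. So it contains the range of $e_f$. It also contains the range of $e'_f=(I-D_f)\,e'_{f/(1+f)}$. Since $I=(I-D_f)+e_f-e'_f$, we get $Y=X$. ∎

## OPERATORS OF RANK ONE

**Proposition 3.** *The algebra $\mathfrak g$ contains a square-zero element of rank one.*

*Proof.* We distinguish two cases.

**Case 1: $\Sigma(K)$ has at most two points for every square-zero $K$.**

Take $K$ as in Proposition 1, and let $V=K_f$, where $f$ is the indicator of a point of $\Sigma(K)$. Then $V\neq0$ is square-zero and $VV^*V=V$. The operators $P=V^*V$ and $P'=VV^*$ are projections with $PP'=P'P=0$. By Lemma 1(a),
$$\mathfrak v:=V\mathfrak gV=\{L\in\mathfrak g: L=P'LP\},$$
and all elements of $\mathfrak v$ are square-zero.

Put $Y=PX$. For $L\in\mathfrak v$ let $a_L=V^*L|_Y$, so that $L=Va_LP$. Let $\mathcal J$ be the space of all $a_L$. Restricting $[V^*,L]$ and its adjoint to $Y$, we see that $a_L\in\mathfrak g(Y)$ and $a_L^*=L^*V|_Y=a_{VL^*V}$. Thus $\mathcal J$ contains $I=a_V$ and is spanned by its Hermitian elements. For $L,M\in\mathfrak v$ we have
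$$L^*M|_Y=a_L^*a_M,\qquad a_{LM^*L}=a_La_M^*a_L,\qquad (a_{LM^*L})^*=a_L^*a_Ma_L^*.\tag{4}$$
If $a_L$ is Hermitian, the first identity shows that $\Sigma(L)$ is the set of non-zero moduli of points of $\sigma(a_L)$. After adding a large multiple of $I$, we conclude that each Hermitian element of $\mathcal J$ has at most two spectral values.

We claim that $\mathcal J$ contains a non-zero projection $p$ with $p\mathcal Jp=\mathbf Cp$. If $\mathcal J=\mathbf CI$, take $p=I$. Otherwise $\mathcal J$ contains a Hermitian $p$ with spectrum $\{0,1\}$, and such an operator is a projection. For Hermitian $b\in\mathcal J$ and real $\lambda$, the operator $pbp+\lambda(I-p)$ is a Hermitian element of $\mathcal J$, by (4). Since $\lambda$ is arbitrary, $pbp|_{pY}$ has only one spectral value, and by (A) it is scalar. This proves the claim.

Now take a non-zero $y\in pY$. By Proposition 2, the space $p\mathcal Jpy=pP\mathfrak gVy$ is dense in $pY$. Hence $\dim pY=1$, and the element $L\in\mathfrak v$ with $a_L=p$ has rank one.

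**Case 2: there is a square-zero $K$ such that $\Sigma=\Sigma(K)$ has at least three points.**

Choose non-empty open sets $U_1,U_2,U_3\subset\Sigma$ with disjoint compact closures in $\Sigma$. Choose functions $\chi_i\in C_0(\Sigma)$ with disjoint supports and $\chi_i=1$ on $U_i$. Let $C_i$ be the space of real continuous functions with compact support in $U_i$. Let $Y_i$ and $Y_i'$ be the closed spans of the ranges of $e_f$, respectively $e'_f$, for $f\in C_i$. These spaces are non-zero.

For $i\ne j$ let $R_{ij}$ be the set of operators
$$r=r_++r_-,\qquad r_+=e_fLe_g,\qquad r_-=e'_gLe'_f\qquad(f\in C_i,\ g\in C_j,\ L\in\mathfrak g).$$
The summands are determined by $r$, because $r_+=e_{\chi_i}re_{\chi_j}$ and $r_-=e'_{\chi_j}re'_{\chi_i}$. Put $N_{ij}=\{r_+:r\in R_{ij}\}$. A product of sets of operators will mean the linear span of the products of their elements.

**Lemma 3.** *(a) $R_{ij}$ is a linear subspace of $\mathfrak g$ consisting of square-zero elements, and $R_{ij}^*=R_{ji}$. The formula $(r_+)^*=(r^*)_+$ defines a continuous map from $N_{ij}$ to $N_{ji}$, and $(e_fLe_g)^*=e_gL^*e_f$.*

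*(b) If $i,j,k$ are distinct, then $N_{ij}N_{jk}\subset N_{ik}$, and $(nm)^*=m^*n^*$ for $n\in N_{ij}$, $m\in N_{jk}$.*

*(c) If $y\in Y_j$ is non-zero, then $N_{ij}y$ is dense in $Y_i$.*

*(d) For each $n\in\overline{N_{ij}}$ there is $r\in\overline{R_{ij}}$ with $r_+=n$ and $\|r\|\le4\|n\|$.*

*Proof.* (a) Since $D_fD_g=D_gD_f=0$, the operator
$$M=D_fLD_g+D_gLD_f=-[D_f,[D_g,L]]$$
belongs to $\mathfrak g$, and $M^*$ is given by the same formula with $L^*$. Substitute $D=e-e'$. Each of the eight resulting terms is a joint eigenvector of $\operatorname{ad}D_{\chi_i}$ and $\operatorname{ad}D_{\chi_j}$, with eigenvalues $\pm1$. The terms with eigenvalues $(1,-1)$ are $e_fLe_g$ and $e'_gLe'_f$. Therefore
$$r=\tfrac14(1+\operatorname{ad}D_{\chi_i})(1-\operatorname{ad}D_{\chi_j})M\in\mathfrak g,\qquad r^*=e_gL^*e_f+e'_fL^*e'_g.$$
Clearly $r^2=(r^*)^2=0$. Replacing $f,g$ by functions equal to 1 on their supports, we obtain
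$$R_{ij}=\{r\in\mathfrak g:\ r=e_fre_g+e'_gre'_f\ \text{ for some } f\in C_i,\ g\in C_j\}.\tag{5}$$
So $R_{ij}$ is a linear space.

The space $Z=\overline{Y_i+Y_j}$ is invariant under $r$ and $r^*$, which act on it as $r_+$ and $(r^*)_+$. Every $n\in N_{ij}$ satisfies $n=ne_g$ for some $g\in C_j$ with $\|g\|\le1$. Hence $n$ has the same norm on $Z$ as on $X$. The same holds for $N_{ji}$, and (B) gives $\|(r^*)_+\|\le2\|r_+\|$.

(b) For $r\in R_{ij}$ and $s\in R_{jk}$ we have $[r,s]=r_+s_+-s_-r_-$. By (5) this element lies in $R_{ik}$, and $[r,s]_+=r_+s_+$. Apply the same formula to $[r,s]^*=[s^*,r^*]$.

(c) Choose $g\in C_j$ with $e_gy\ne0$, and apply Proposition 2 to the vector $e_gy$.

(d) Let $r\in R_{ij}$. Put $\rho=\|(r+r^*)|_Z\|\le3\|r_+\|$ and $h(t)=\min(t,\rho)$. Form $r_h$ by Lemma 1, applied to $r$. Then $\|r_h\|\le\rho$, and $r_h\in R_{ij}$ by (5) and polynomial approximation. The restriction $r|_Z$ is square-zero with $\Sigma(r|_Z)\subset(0,\rho]$, and $h(t)=t$ on this set. Thus $r_h|_Z=(r|_Z)_h=r|_Z$, that is, $(r_h)_+=r_+$.

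So every $n\in N_{ij}$ has a lift of norm at most $3\|n\|$. An element $n$ of the closure is the sum of a series in $N_{ij}$ whose norms add up to at most $\frac43\|n\|$. Lift it term by term. ∎

Let $B_0$ be the complex linear span of
$$\{e_f:f\in C_1\},\qquad N_{12}N_{23}N_{31},\qquad N_{13}N_{32}N_{21},$$
and let $B$ be its norm closure. All operators in $B$ have range in $Y_1$.

**Lemma 4.** *Restriction to $Y_1$ identifies $B$ isometrically with a $C^*$-algebra contained in $\mathfrak g(Y_1)$. For every non-zero $y\in Y_1$ the space $By$ is dense in $Y_1$. Moreover, $N_{21}B\subset\overline{N_{21}}$, and $(nb)^*=b^*n^*$ for $n\in N_{21}$, $b\in B$.*

*Proof.* Lemma 3(b) gives
$$N_{21}(N_{12}N_{23})N_{31}\subset (N_{21}N_{13})N_{31}\subset N_{23}N_{31}\subset N_{21},$$
$$(N_{21}N_{13})(N_{32}N_{21})\subset N_{23}N_{31}\subset N_{21}.$$
Thus $N_{21}B_0\subset N_{21}$, and by symmetry $N_{31}B_0\subset N_{31}$. It follows that $B_0$ is an algebra. Each $b\in B_0$ equals $be_f$ for some $f\in C_1$ with $\|f\|\le1$, so restriction to $Y_1$ is isometric.

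On $Y_1$ the operator $e_f$ agrees with the Hermitian operator $D_f$. Consider next $b=n_1n_2n_3$, where $n_1\in N_{12}$, $n_2\in N_{23}$, $n_3\in N_{31}$. Write $n_1=r_+$ and $n_2n_3=s_+$, with $r\in R_{12}$ and $s\in R_{21}$. On $Y_1$, the operators $[r,s]$ and $[r,s]^*$ act as $b$ and $n_3^*n_2^*n_1^*$. The products in $N_{13}N_{32}N_{21}$ are treated in the same way. Hence $B|_{Y_1}$ is a closed $*$-stable subalgebra of $\mathfrak g(Y_1)$. After adjoining the identity we may apply (C).

The formula $(nb)^*=b^*n^*$ follows from Lemma 3(a),(b) along the two displayed chains, and then by continuity. The density of $By$ follows from three applications of Lemma 3(c). ∎

The next lemma is the main step.

**Lemma 5.** *The space $Y_1$ is a Hilbert space, and the action of $B$ on it is an irreducible $*$-representation.*

*Proof.* Fix $f\in C_1$ with $0\le f\le1$ and a unit vector $x\in Y_1$ with $e_fx=x$. The functional $\omega(d)=J(x)(dx)$ is a state of $B$. Let $(\pi,\mathcal H,\xi)$ be its GNS representation, extended to $B+\mathbf CI$ by $\pi(I)=I$. Put $M=\pi(B)''$. Let $s\in M$ be the support of $\omega$, that is, the projection onto $\overline{M'\xi}$. If $dx=0$, then $\omega(d^*d)=0$. Thus, for $d\in B+\mathbf CI$,
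$$dx=0\quad\Longrightarrow\quad\pi(d)\xi=0\quad\Longrightarrow\quad\pi(d)s=0.\tag{6}$$

We show that $\pi$ is irreducible. Suppose not. Then $s$ is not a minimal projection of $M$. Choose a projection $p\in M$ with $0\ne p\le s$ and $p\neq s$. Recall that no non-zero subprojection of $s$ in $M$ annihilates $\xi$.

*Step 1. There are an element $a\ge0$ of $B$, a self-adjoint $b\in I+B$ and a non-zero projection $q\le s$ in $M$ such that*
$$ba=0,\qquad ax\ne0,\qquad\pi(a)q=0,\qquad\pi(b)q=q.\tag{7}$$

Put $\eta=\frac18\|(s-p)\xi\|>0$. Approximating $s-p$ strongly, we find $a_0\in B$ with
$$\|\pi(a_0)\xi\|>4\eta,\qquad\|\pi(a_0)p\xi\|<\eta\|p\xi\|.$$
Let $p_0\le p$ be the spectral projection of $p\,\pi(a_0^*a_0)\,p$, taken in $pMp$, for the interval $[0,\eta^2]$. Then $p_0\ne0$ and $\|\pi(a_0)p_0\|\le\eta$.

We use the non-commutative Lusin theorem [Pe, 2.7.3]. It says that for $T\in M$, a projection $p_0\in M$ and $\varepsilon>0$, there are a projection $q\le p_0$ in $M$ and $T_1\in\pi(B)$ with
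$$\|(p_0-q)\xi\|\le\varepsilon,\qquad T_1q=Tq,\qquad\|T_1\|\le\|Tp_0\|+\varepsilon.$$
Apply it to $T=\pi(a_0)$ with $\varepsilon<\min(\eta,\|p_0\xi\|)$. We get $q\neq0$ and $a_1\in B$ with $\pi(a_1)=T-T_1$. Then $\pi(a_1)q=0$ and $\|\pi(a_1)\xi\|>2\eta$.

For small $\theta>0$ put $a=(a_1^*a_1-\theta)_+$ and $b=h(a_1^*a_1)$, where $h$ is real and continuous, $h(0)=1$, and $h=0$ on $[\theta,\infty)$. Then $\pi(a)\xi\ne0$, so $ax\ne0$ by (6). The other relations in (7) are clear.

*Step 2. A functional carried by $q$.*

Choose a bounded net $(d_\lambda)$ in $B$ with $\pi(d_\lambda)\to q$ weakly. Let $\varphi$ be a weak-star cluster point of the functionals $y\mapsto J(x)(d_\lambda y)$ on $Y_1$. Then
$$\varphi(dx)=\langle q\pi(d)\xi,\xi\rangle\qquad(d\in B).$$
In particular, $\varphi(x)=\varphi(e_fx)=\|q\xi\|^2\ne0$. Since $Bx$ is dense in $Y_1$, we have, for $d\in B+\mathbf CI$,
$$\pi(d)q=0\quad\Longrightarrow\quad\varphi(d^*y)=0\ \text{ for all } y\in Y_1.\tag{8}$$
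By (6) and (7), it follows that $\varphi\circ e_f=\varphi\circ b=\varphi$ on $Y_1$. Also $\varphi(aw)=0$ for every $w\in X$: apply (8) to $d=a^{1/2}$ and $y=a^{1/2}w$.

*Step 3. The contradiction.*

Let $n\in N_{21}$ and $c\in N_{13}N_{32}$ be arbitrary. By Lemmas 3(d) and 4 there is $r\in\overline{R_{21}}$ with $r_+=nb$. The Hermitian operator $H=r+r^*$ acts as $nb$ on $Y_1$ and as $bn^*$ on $Y_2$. In particular, it annihilates the non-zero vector $ax$. By Lemma 2(a) there are Hermitian operators $H_k$, converging strongly to $H$, such that
$$H_k(ax+x/k)=0$$
for all large $k$.

For $d\in B_0$, the product $cH_kd$ is unchanged if we replace $H_k$ by $e_gH_ke_{g'}\in N_{21}$, with suitable $g\in C_2$ and $g'\in C_1$. So this product lies in $B_0$, and its adjoint is $d^*H_kc^*$. By continuity,
$$d_k:=cH_k(a+e_f/k)\in B,\qquad d_k^*=(a+e_f/k)H_kc^*.$$
Now $d_kx=0$. By (6) and (8), $\varphi(d_k^*y)=0$ for all $y\in Y_1$. Since $\varphi\circ a=0$ on $X$, this means that $\varphi(e_fH_kc^*y)=0$. Let $k\to\infty$. As $c^*y\in Y_2$, we obtain
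$$0=\varphi(e_fHc^*y)=\varphi(e_fb\,n^*c^*y)=\varphi(n^*c^*y).$$
The vectors $n^*c^*y$ span $N_{12}N_{23}N_{31}Y_1$, which is dense in $Y_1$ by Lemma 3(c). Hence $\varphi=0$, a contradiction. Thus $\pi$ is irreducible.

It remains to identify $Y_1$ with $\mathcal H$. By Kadison's transitivity theorem [Pe, 2.7.5], every unit vector of $\mathcal H$ has the form $\pi(u)\xi$ with $u$ unitary in the unitization of $B$. Such a $u$ acts isometrically on $Y_1$. Consequently, for $d\in B$,
$$\|\pi(d)\xi\|=\sup_u|\omega(u^*d)|=\sup_u|J(x)(u^*dx)|\le\|dx\|.$$
So $dx\mapsto\pi(d)\xi$ extends to a contraction $\Phi:Y_1\to\mathcal H$ intertwining the actions of $B$. Its kernel is closed, $B$-invariant and does not contain $x$. By Lemma 4 the kernel is zero. Finally, every unit vector $\pi(u)\xi$ of $\mathcal H$ is the image of a unit vector $ux$. Therefore $\Phi$ is a surjective isometry. ∎

We return to Case 2. We may permute the indices, and we may replace $K$ by $K^*$, which interchanges $e$ and $e'$. So Lemma 5 shows that all the spaces $Y_i$ and $Y_i'$ are Hilbert spaces.

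Keep $x$ and $f$ as in Lemma 5, and let $p$ now denote the orthogonal projection of $Y_1$ onto $\mathbf Cx$. By Kaplansky's density theorem there is a bounded net $(b_\lambda)$ in $B$ converging strongly to $p$ on $Y_1$. Fix $n\in N_{21}$ with $nx\ne0$. By Lemma 3(d) there is a bounded net $(r_\lambda)$ in $\overline{R_{21}}$ with $(r_\lambda)_+=nb_\lambda e_f$.

The two summands of $r_\lambda$ take values in the reflexive spaces $Y_2$ and $Y_1'$. Those of $r_\lambda^*$ take values in $Y_1$ and $Y_2'$. Along a subnet, all four converge in the weak operator topology. By (A), the limit $r$ of $r_\lambda$ lies in $\mathfrak g$, and $r^*=\lim r_\lambda^*$. We have $r=r_++r_-$, where
$$r_+=npe_f=e_{\chi_2}r_+e_{\chi_1},\qquad r_-=e'_{\chi_1}r_-e'_{\chi_2},\qquad r_-X\subset Y_1'.$$
There is a similar decomposition of $r^*$ with the indices interchanged. Hence $r$ is square-zero, and $r_+$ has rank one. If $r_-=0$, we are done.

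Suppose that $r_-\ne0$, and put $V=K_{\chi_1}$. Since $VV^*r_-=r_-$ and $r_+V^*V=r_+$, the operators $V^*r_-$ and $r_+V^*$ are non-zero. By Proposition 2 there is $L\in\mathfrak g$ with $r_+V^*LV^*r_-\ne0$. On the other hand, $r_-V^*=0$ and $V^*r_+=0$. Therefore
$$r\,(V^*LV^*)\,r=r_+V^*LV^*r_-.$$
This operator has rank one, and by Lemma 1(a) it is a square-zero element of $\mathfrak g$. Proposition 3 is proved. ∎

## MAIN THEOREM

**Theorem 1.** *Let $X$ be a separable complex Banach space whose group of surjective linear isometries acts transitively on the unit sphere. If there is a Hermitian operator on $X$ which is not a multiple of the identity, then $X$ is isometric to a Hilbert space.*

*Proof.* Let $K$ be given by Proposition 3. The operators $K^*K$ and $KK^*$ have rank at most one and annihilate each other. By Lemma 1 they have a common eigenvalue $c>0$. Thus $K^*K-KK^*$ is a Hermitian operator of rank two with simple eigenvalues $\pm c$. By transitivity, for every unit vector $w$ there is a Hermitian operator $H_w$ of rank two such that $\ker(H_w-c)=\mathbf Cw$.

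Take finitely many unit vectors $w_j$, and let $F$ be the sum of the ranges of the $H_{w_j}$. This finite-dimensional space contains the $w_j$ and is invariant under the $H_{w_j}$. Choose an inner product on $F$ invariant under its compact isometry group. For $w=w_j$, the operator $H_w|_F$ is self-adjoint for this inner product. So the range of $(H_w-c)|_F$ is the orthogonal complement of $w$. By (2), $J(w)$ vanishes on this range. Hence
$$J(w)(y)=\frac{\langle y,w\rangle}{\langle w,w\rangle}\qquad(y\in F).\tag{9}$$

Now let $\Pi\subset X$ be a two-dimensional subspace. Choose unit vectors $u,v\in\Pi$ with $J(u)(v)=0$, and put $w_0=(u+v)/\|u+v\|$. Given a unit vector $w\in\Pi$, apply the preceding construction to $u,v,w_0,w$, and normalize by $\langle u,u\rangle=1$. Formula (9) for $u$ and for $w_0$ gives
$$\langle v,u\rangle=0,\qquad\langle v,v\rangle=\frac{J(w_0)(v)}{J(w_0)(u)}.$$
So the restriction of the inner product to $\Pi$ does not depend on $w$. With this one inner product, (9) holds on $\Pi$ for every unit vector $w\in\Pi$.

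It follows that $\log\|w\|$ and $\frac12\log\langle w,w\rangle$ have the same derivative on the connected set $\Pi\setminus\{0\}$. Hence the norm of $\Pi$ is Euclidean. The parallelogram law therefore holds in $X$, and the theorem is proved. ∎

**Corollary.** *A separable complex transitive space $X$ is a Hilbert space in each of the following cases.*

*(a) $X=X_0\oplus X_1$ with non-zero closed summands, and $\|x_0+\lambda x_1\|=\|x_0+x_1\|$ for all $x_j\in X_j$ and $|\lambda|=1$.*

*(b) Some unital $C^*$-algebra has a contractive unital representation on $X$ whose image does not consist of scalars.*

*(c) Some connected Lie group has a norm-continuous isometric representation on $X$ whose image does not consist of scalars.*

*Proof.* In (a), the projection onto $X_1$ is Hermitian. In (b), unitaries act isometrically, so self-adjoint elements act as Hermitian operators. In (c), some one-parameter subgroup acts by $e^{itH}$ with $H$ bounded and non-scalar. ∎

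*Comments.*

1. Part (b) covers, in dimension greater than one, ideal function spaces, the vector-valued spaces $E(Y)$ built on them, and non-commutative symmetric spaces. It also covers any equivalent norm on such a space for which one non-scalar group $e^{ith}$ of multiplications remains isometric. For instance, if $p\ne2$, no transitive renorming of $L_p[0,1]$ can be invariant under the operators $f\mapsto e^{it\chi_A}f$ for even one set $A$ with $0<|A|<1$.

2. Neither separability nor exact transitivity can be dropped. For $1\le p<\infty$, $p\neq2$, the space $L_p[0,1]$ has a dense orbit on its sphere and its non-trivial countable ultrapowers are transitive. All these spaces have many Hermitian multiplications. In the proof, separability is used only for smoothness and for Lemma 2.

3. Two cases of the rotation problem remain open. One is that of complex spaces with $\mathrm{Herm}(X)=\mathbf RI$. The other is that of real spaces. Complexification does not reduce the real case to Theorem 1, because Lemma 2 is then available only at real vectors, whereas Proposition 1 applies it at vectors with one-sided spectrum.

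## Literature

[Am] S.A. Amitsur, *Generalized polynomial identities and pivotal monomials*, Trans. Amer. Math. Soc. **114** (1965), 210–226.

[Ba] S. Banach, *Théorie des opérations linéaires*, Warszawa, 1932.

[Be] G. Benkart, *On inner ideals and ad-nilpotent elements of Lie algebras*, Trans. Amer. Math. Soc. **232** (1977), 61–81.

[BeMo] S. Berman, R.V. Moody, *Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy*, Invent. Math. **108** (1992), 323–347.

[BeRo] J. Becerra Guerrero, A. Rodríguez-Palacios, *Transitivity of the norm on Banach spaces*, Extracta Math. **17** (2002), 1–58.

[BoDu] F.F. Bonsall, J. Duncan, *Numerical Ranges of Operators on Normed Spaces and of Elements of Normed Algebras*, and *Numerical Ranges II*, Cambridge Univ. Press, 1971 and 1973.

[Ca] F. Cabello Sánchez, *Wheeling around Mazur rotations problem*, arXiv:2109.01906.

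[CDKKLM] F. Cabello Sánchez, S. Dantas, V. Kadets, S.K. Kim, H.J. Lee, M. Martín, *On Banach spaces whose group of isometries acts micro-transitively on the unit sphere*, arXiv:1906.09279.

[CFR] F. Cabello Sánchez, V. Ferenczi, B. Randrianantoanina, *On Mazur rotations problem and its multidimensional versions*, arXiv:2012.08344.

[Ef] E.G. Effros, *Transformation groups and $C^*$-algebras*, Ann. of Math. **81** (1965), 38–55.

[FeRo] V. Ferenczi, C. Rosendal, *Non-unitarisable representations and maximal symmetry*, arXiv:1409.0141.

[Ka] W. Kaup, *A Riemann mapping theorem for bounded symmetric domains in complex Banach spaces*, Math. Z. **183** (1983), 503–529.

[KaWo] N.J. Kalton, G.V. Wood, *Orthonormal systems in Banach spaces and their applications*, Math. Proc. Cambridge Philos. Soc. **79** (1976), 493–510.

[Lu] G. Lumer, *On the isometries of reflexive Orlicz spaces*, Ann. Inst. Fourier **13** (1963), 99–109.

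[Pe] G.K. Pedersen, *$C^*$-Algebras and Their Automorphism Groups*, Academic Press, 1979.

[Ra] B. Randrianantoanina, *A note on Banach–Mazur problem*, arXiv:math/0110202.

[SkZa] A. Skorik, M. Zaidenberg, *On isometric reflexions in Banach spaces*, arXiv:math/9512204.

[Za] M.G. Zaidenberg, *A representation of isometries on function spaces*, preprint, Institut Fourier, 1995.
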